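\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}[1]{\mathrm{e}^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caN}{\mathcal{N}}

\begin{document}

\title[Continuity of the Curie transition]{Continuity of the Curie transition\\ in quantum Heisenberg models}
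\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spontaneous magnetisation of the nearest-neighbour quantum Heisenberg ferromagnet on $\bbZ^d$, $d\geq3$, is a continuous function of the temperature, for every value of the spin. In particular, it vanishes at the Curie point. The result extends to the \textsc{xy}-model and to all anisotropies $\Delta\in(-1,1]$, with joint continuity in temperature and anisotropy. We also show that, at every temperature, the magnetisation has the same length in all ergodic Gibbs states. The proofs combine the Lee--Yang theorem with a multiscale analysis of the spin stiffness, and do not use reflection positivity.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

We study how the spontaneous magnetisation $m^\star$ of a quantum Heisenberg ferromagnet disappears as the temperature is raised. On the complete graph this can be computed. Bj\"ornberg, Fr\"ohlich and Ueltschi \cite{BFU} found that $m^\star$ vanishes like $(\beta-\beta_{\rm c})^{1/2}$ for every spin, and that the averaged spin is uniformly distributed on a sphere of radius $m^\star$ (on a circle, for the anisotropic models). They proposed that the same pattern of symmetry breaking occurs on $\bbZ^d$, $d\geq3$. On the lattice, too, the transition is expected to be continuous. This is what we prove.

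Continuity does not follow from symmetry alone. The magnetisation of the quantum interchange model on the complete graph jumps when $S\geq1$ \cite{BFU}, and some nearest-neighbour classical ferromagnets with $O(3)$ symmetry have first-order transitions \cite{ES}. For the three-dimensional Ising model, continuity is a theorem of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}, extended to the quantum Ising model by Bj\"ornberg \cite{Bjo}. Those proofs use random currents, correlation inequalities and the infrared bound. The quantum Heisenberg ferromagnet is not reflection positive \cite{Spe}, and it violates the second Griffiths inequality \cite{HS}.

For this model, even the existence of an ordered phase was established only recently, in a preprint of OpenAI \cite{O1}. A companion preprint \cite{O2} proves the spherical law of \cite{BFU} for $d=3$. Both results concern sufficiently low temperatures. On the disordered side, Heeney, Lis, Ryan and Ueltschi \cite{HLRU} have proved a Simon--Lieb inequality for the spin-$\frac12$ \textsc{xy}-model, and deduced that exponential decay holds on an open set of temperatures. None of these results excludes a jump of $m^\star$.

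The function $m^\star$ is automatically upper semicontinuous. We therefore have to show that whenever $m^\star>0$, however small it is, almost the same magnetisation is present for nearby parameters. There are two steps.

The first step excludes the coexistence of phases whose magnetisations have different lengths. As in \cite{O2}, we penalise the squared magnetisation of large blocks, realise the penalty by random perturbations that respect the Lee--Yang theorem, and continue analytically in the magnetic field. The realisation in \cite{O2} depends on a low-temperature estimate. Ours consists of short modulations of the couplings in imaginary time, in the spirit of pulse sequences in magnetic resonance \cite{HW}, and it works at every temperature.

The second step is the main one. For nearby parameters, large blocks of spins still have the right length, but their directions might become disordered on a much larger scale. We apply a weak field in a cube and consider the cost of twisting its direction. This cost is the Dirichlet form of an electrical network. We show that networks obtained with different fields satisfy an approximate form of the rule for eliminating vertices from a network. In dimensions $d\geq3$ this forces the conductances to grow from one scale to the next, which prevents the loss of order.

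\subsection*{Organization of the paper}
Section \ref{sec results} contains the statements. Section \ref{sec LY} collects what we need from Lee--Yang theory. The first step is carried out in Section \ref{sec length}, and the second in Sections \ref{sec stiff} and \ref{sec cont}. Two auxiliary lemmas are proved in the appendices.

\section{Setting and results}
\label{sec results}

Let $S\in\{\frac12,1,\frac32,\dots\}$ and $\Lambda_N=(\bbZ/N\bbZ)^d$. Let $\vec S_x=(S_x^{(1)},S_x^{(2)},S_x^{(3)})$ be the spin-$S$ operators at the site $x$, and put $S_x^\pm=S_x^{(1)}\pm\ii S_x^{(2)}$. The Hamiltonian is
\begin{equation}
H=-2\sum_{\{x,y\}}\bigl(S_x^{(1)}S_y^{(1)}+S_x^{(2)}S_y^{(2)}+\Delta S_x^{(3)}S_y^{(3)}\bigr),\qquad \Delta\in(-1,1],
\end{equation}
where the sum is over nearest neighbours in $\Lambda_N$. The isotropic ferromagnet has $\Delta=1$ and the \textsc{xy}-model has $\Delta=0$. The pressure and the spontaneous magnetisation are
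\begin{equation}\label{def m}
\begin{split}
p(\beta,\Delta,h)&=\lim_{N\to\infty}N^{-d}\log\Tr\e{-\beta H+h\sum_xS_x^{(1)}},\\
m^\star(\beta,\Delta)&=\lim_{h\downarrow0}\frac{p(\beta,\Delta,h)-p(\beta,\Delta,0)}{h}.
\end{split}
\end{equation}

\subsection{Continuity of the magnetisation}

\begin{theorem}[Continuity]\label{thm cont}
For every $d\geq3$ and every $S$, the function $m^\star$ is continuous on $(0,\infty)\times(-1,1]$.
\end{theorem}

Let $\beta_{\rm c}(\Delta)=\inf\{\beta:m^\star(\beta,\Delta)>0\}$. It is positive, since the Gibbs state is unique at high temperatures. It is finite for $\Delta=1$ by \cite{O1}; for $\Delta\leq0$, order at low temperatures is obtained from infrared bounds \cite{DLS,BU}. Our proofs do not use these existence results.

\begin{corollary}[The Curie point]\label{cor crit}
Let $d\geq3$, and let $\Delta\in(-1,1]$ be such that $\beta_{\rm c}=\beta_{\rm c}(\Delta)$ is finite. Then
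\[
\lim_{\beta\to\beta_{\rm c}}m^\star(\beta,\Delta)=m^\star(\beta_{\rm c},\Delta)=0,
\]
and the zero-field Gibbs states on $\Lambda_N$ at $\beta_{\rm c}$ satisfy $N^{-2d}\sum_{x,y}\langle S_x^{(1)}S_y^{(1)}\rangle\to0$.
\end{corollary}

Theorem \ref{thm cont} also shows that the ordered region $\{m^\star>0\}$ is open in $(0,\infty)\times(-1,1]$. Thus order survives a small change of anisotropy at every temperature where it is present.

\subsection{Gibbs states}

Let $\caG=\caG_{\beta,\Delta}$ be the set of translation-invariant Gibbs (KMS) states on $\bbZ^d$ in zero field, and let $\tau_x$ denote translations. We use the following standard facts; see \cite[Sections 5.3 and 6.2]{BR} and \cite{Isr}.

\begin{itemize}
\item[(G1)] A translation-invariant state belongs to $\caG$ if and only if it maximises the mean entropy minus $\beta$ times the mean energy. The maximum is $p(\beta,\Delta,0)$. The set $\caG$ is compact, and each $\omega\in\caG$ is the barycentre of a unique probability measure on the ergodic states in $\caG$.
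\item[(G2)] If $A$ is local and Hermitian, the right derivative at $\eta=0$ of the pressure associated with $-\beta H+\eta\sum_x\tau_xA$ is $\max_{\omega\in\caG}\omega(A)$. In particular, $m^\star=\max_{\omega\in\caG}\omega(S_0^{(1)})$.
\item[(G3)] A state is KMS if and only if
\[
\beta\,\omega(A^*[H,A])\geq\omega(A^*A)\log\frac{\omega(A^*A)}{\omega(AA^*)}
\]
for all local $A$. In that case $\omega([H,A])=0$ for all local $A$.
\end{itemize}
The right side in (G3) is convex and lower semicontinuous in $\omega$, which gives the following.
\begin{itemize}
\item[(G4)] Consider Gibbs states on tori, with parameters tending to $(\beta,\Delta)$ and with site-dependent fields tending uniformly to zero. Average their translates over cubes whose sides tend to infinity. Then every limit point belongs to $\caG_{\beta,\Delta}$.
\end{itemize}

Put $\kappa=1$ if $\Delta=1$, and $\kappa=0$ otherwise. For a triple $\vec M$ of numbers or operators, write
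\[
|\vec M|^2=(M^{(1)})^2+(M^{(2)})^2+\kappa(M^{(3)})^2.
\]
Let $\bbS$ be the unit sphere in $\bbR^3$ if $\kappa=1$, and the unit circle in the 1--2 plane if $\kappa=0$. The rotations of $\bbS$ are symmetries of $H$, so $|\omega(\vec S_0)|\leq m^\star$ for all $\omega\in\caG$. Let $\Box_L=\{-L,\dots,L\}^d$ and $\vec\Sigma_L=|\Box_L|^{-1}\sum_{x\in\Box_L}\vec S_x$.

\begin{theorem}[Length of the magnetisation]\label{thm length}
Let $d\geq1$, $\beta>0$ and $\Delta\in(-1,1]$. Every ergodic $\omega\in\caG$ satisfies $|\omega(\vec S_0)|=m^\star$. Consequently, if $\omega\in\caG$ is invariant under the rotations of $\bbS$, then for all $h\in\bbC$
\[
\lim_{L\to\infty}\omega\bigl(\e{h\Sigma_L^{(1)}}\bigr)=
\begin{cases}\sinh(hm^\star)/(hm^\star)&\text{if }\Delta=1,\\ I_0(hm^\star)&\text{if }\Delta<1,\end{cases}
\]
where $I_0$ is the modified Bessel function.
\end{theorem}

These are the spin-density Laplace transforms found on the complete graph in \cite[Theorems 2.1 and 2.2]{BFU}. Here the infinite-volume limit is taken before the spatial average. We do not prove that the two limits can be taken together; for $d=3$, $\Delta=1$ and low temperatures this is done in \cite{O2}. We also do not prove that $m^\star$ is monotone in $\beta$, and we obtain no critical exponents. The antiferromagnetic point $\Delta=-1$ is excluded because the construction in Section \ref{sec length} needs $1+\Delta>0$.

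\section{Pseudo-sites and the Lee--Yang theorem}
\label{sec LY}

As in \cite{Nac} and \cite[Section 3.2]{BFU}, we replace each site $x$ by $2S$ pseudo-sites, each carrying a copy of $\bbC^2$. Two pseudo-sites form an \emph{edge} if their sites are neighbours; the resulting graph is connected. Let $\sigma_i^{(a)}$ be the Pauli matrices at the pseudo-site $i$, and put $\sigma_i^\pm=\frac12(\sigma_i^{(1)}\pm\ii\sigma_i^{(2)})$. We identify $\vec S_x$ with the sum of $\frac12\vec\sigma_i$ over the pseudo-sites of $x$. Let $P_x$ project onto the symmetric tensors at $x$, and let $P=\prod_xP_x$. Define
\begin{equation}
k_{ij}^\delta=\tfrac12\bigl(\sigma_i^{(1)}\sigma_j^{(1)}+\sigma_i^{(2)}\sigma_j^{(2)}+\delta\,\sigma_i^{(3)}\sigma_j^{(3)}\bigr),\qquad K=\sum_{\text{edges }\{i,j\}}k_{ij}^\Delta.
\end{equation}
Then $K$ commutes with each $P_x$, and it equals $-H$ on the range of $P$. We have $k^\delta_{ij}=\frac{1+\delta}2k^1_{ij}+\frac{1-\delta}2k^{-1}_{ij}$, and $T_{ij}=k_{ij}^1+\frac12$ is the transposition of $i$ and $j$. We regard states in $\caG$ as states of the pseudo-site system with $\omega(P_x)=1$. They satisfy $\omega([K,A])=0$ for every local $A$.

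Call an operator \emph{admissible} if, up to an additive constant, it has the form
\[
\sum_{i\neq j}\bigl(J_{ij}k_{ij}^1+J'_{ij}k_{ij}^{-1}\bigr)+\sum_i\bigl(a_i\sigma_i^++b_i\sigma_i^-\bigr),\qquad J_{ij},\,J'_{ij},\,\Re a_i,\,\Re b_i\geq0.
\]
Let $\caK=\{v\in\bbC^2:\langle v,\sigma^{(1)}v\rangle>0\}$. The next lemma is a version of the Lee--Yang theorems of Asano \cite{Asa}, Suzuki and Fisher \cite{SF}, and Dunlop \cite{Dun}. A proof is given in Appendix \ref{app LY}.

\begin{lemma}\label{lem LY}
Let $A\neq0$ be a finite product of factors of the following kinds: the projection $P$; time-ordered exponentials of piecewise continuous families of admissible operators; matrices on one pseudo-site that map $\caK$ into itself. Then $\Tr\bigl(A\,\e{\zeta\sum_xS_x^{(1)}}\bigr)\neq0$ whenever $\Re\zeta>0$.
\end{lemma}

Let $\Omega$ be the set of pairs $a,b\in\bbC^{\Lambda_N}$ all of whose entries have positive real part. For $(a,b)\in\Omega$ put
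\[
Z_{a,b}(A)=\Tr\Bigl(AP\,\e{\beta K+\frac12\sum_x(a_xS_x^++b_xS_x^-)}\Bigr),\qquad\langle A\rangle_{a,b}=\frac{Z_{a,b}(A)}{Z_{a,b}(1)}.
\]
Part (b) below is an instance of the Rayleigh inequality for stable polynomials, see \cite{BBL}.

\begin{lemma}\label{lem cons}
We have $Z_{a,b}(1)\neq0$ on $\Omega$. Moreover:
\begin{itemize}
\item[(a)] $\Re\langle S_x^+\rangle_{a,b}\geq0$.
\item[(b)] If $a$ and $b$ are real, then $\langle\sigma_i^+\sigma_j^-\rangle_{a,b}\geq\langle\sigma_i^+\rangle_{a,b}\langle\sigma_j^-\rangle_{a,b}$ for $i\neq j$.
\item[(c)] Let $s\mapsto(a(s),b(s))$ be an analytic map from $\{|s|<\frac32\}$ to $\Omega$, with $a(0)=b(0)$ real. If $B$ and $B'$ each act on one pseudo-site, then $|\langle BB'\rangle_{a(s),b(s)}|\leq C\|B\|\,\|B'\|$ for $|s|\leq1$, where $C$ is an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $g_0=\e{\sigma^{(1)}}$ maps $\overline\caK\setminus\{0\}$ into $\caK$. So do all matrices $g,g'$ in some open ball around $g_0$. For $i\neq j$, consider
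\[
Z_{a,b}(1),\quad Z_{a,b}(1+\alpha\sigma_i^+),\quad Z_{a,b}\bigl((1+\alpha\sigma_i^+)(1+\alpha'\sigma_j^-)\bigr),\quad Z_{a,b}(g_ig'_j)
\]
as analytic functions of $(a,b)\in\Omega$, of $\alpha,\alpha'$ with positive real parts, and of $g,g'$ in this ball. By Lemma \ref{lem LY} with $\zeta\downarrow0$, each is a locally uniform limit of zero-free functions. None vanishes identically: take $a=b$ real, with $\alpha,\alpha'$ small or $g=g'=g_0$. By Hurwitz's theorem, none has a zero. In particular $1+\alpha\langle\sigma_i^+\rangle_{a,b}\neq0$ for $\Re\alpha>0$, which gives (a).

For (b), let $r$, $r'$, $r''$ be the expectations of $\sigma_i^+$, $\sigma_j^-$, $\sigma_i^+\sigma_j^-$; they are real. A rotation about the 3-axis multiplies $a,\alpha$ by $\e{\ii\vartheta}$ and $b,\alpha'$ by $\e{-\ii\vartheta}$. Taking $\vartheta$ slightly larger than $-\pi/2$, we see that
\[
1+\alpha r+\alpha'r'+\alpha\alpha'r''\neq0\qquad\text{if }\Im\alpha>0>\Im\alpha'.
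\]
If $r''<rr'$, this fails for $\alpha=\ii$ and $\alpha'=-(1+\ii r)/(r'+\ii r'')$.

For (c), we may assume that $B$ and $B'$ act on distinct pseudo-sites $i,j$. If a linear functional has no zero in a ball of radius $\varrho$, its norm is at most $1/\varrho$ times its modulus at the centre. Applying this to $g$ and then to $g'$ gives
\[
|Z_{a,b}(BB')|\leq C\|B\|\,\|B'\|\,|Z_{a,b}(g_{0,i}g_{0,j})|\qquad\text{on }\Omega.
\]
Hence $\psi(s)=Z_{a(s),b(s)}(1)/Z_{a(s),b(s)}(g_{0,i}g_{0,j})$ is analytic, zero-free and bounded by $C$. Also $\psi(0)\geq\e{-2}$, because $s=0$ corresponds to a state. Harnack's inequality for $\log(C/|\psi|)$ bounds $|\psi|$ from below on $|s|\leq1$, and (c) follows.
\end{proof}

\section{Length of the magnetisation -- Proof of Theorem \ref{thm length}}
\label{sec length}

In this section $\beta$ and $\Delta$ are fixed. We show that, to first order, the Lee--Yang theorem tolerates couplings of the wrong sign between arbitrary pairs of spins.

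\subsection{Pulses}

Fix a smooth real function $\chi\not\equiv0$, supported in $(-1,0)$, such that
\begin{equation}\label{chi}
\int t^n\chi(t)\,\dd t=0\quad(n=0,1,2),\qquad|\chi'|\leq\frac{1+\Delta}8.
\end{equation}
We say that an operator $k$ is \emph{elementary} in either of two cases:
\begin{itemize}
\item $k=k^\delta_{ll'}$, where $l\neq l'$ and $\delta\in[-1,1]$;
\item $k=-k^\delta_{ll'}$, where $\{l,l'\}$ is an edge and $\delta\in\{\Delta,\kappa\}$.
\end{itemize}
A \emph{pulse} consists of a duration $s\in(0,s_0]$, an edge $\{i,j\}$ and an elementary operator $k$. During the time interval $[-s,0]$ it replaces the generator $K$ by
\begin{equation}\label{pulse}
K+s^{3/2}k+\chi'(t/s)\,T_{ij}.
\end{equation}
Let $U$ be the time-ordered exponential of \eqref{pulse} over $[-s,0]$, with later times on the left, and put $V=U\e{-sK}$.

We will use the usual commutator expansion for short imaginary times. Suppose that a time-dependent generator is a sum of two-body terms, whose norms add up to at most a constant at each pseudo-site. Its $n$-fold nested commutators with a two-body operator of norm one are then bounded by $C^n(n+1)!$, whatever the range of the terms. The time integrations contribute $s_0^n/n!$. So the expansion converges uniformly in the volume if $s_0=s_0(d,S,\beta)<\min(1,\beta/2)$ is small enough. In particular, $V$ has a norm limit as $N\to\infty$, again denoted by $V$, and we may assume that $\|V^*V-1\|\leq\frac12$.

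Write $T=T_{ij}$, $\caD X=[T,[T,X]]=2(X-TXT)$ and $c_\chi=\int\chi^2$.

\begin{lemma}\label{lem pulse}
As $s\downarrow0$, in norm,
\[
V^*V-1=2s^{5/2}k+c_\chi s^3\,\caD K+c_\chi s^{9/2}\,\caD k+\tfrac13s^{9/2}[K,[K,k]]+O(s^5).
\]
\end{lemma}

\begin{proof}
Put $\lambda=s^{3/2}$ and $g(t)=s\chi(t/s)$. We factor $\e{g(t)T}$ out of the evolution, on the left. Since $g(-s)=g(0)=0$, the operator $V$ is the time-ordered exponential over $[-s,0]$ of
\[
B(t)=\e{-tK}\Bigl(\e{-g(t)T}(K+\lambda k)\e{g(t)T}-K\Bigr)\e{tK}.
\]
Both $t$ and $g$ are $O(s)$. Expanding in commutators gives, uniformly in the volume,
\[
\begin{split}
B(t)={}&\lambda\bigl(k-t[K,k]+\tfrac12t^2[K,[K,k]]\bigr)-g\,\e{-tK}[T,K+\lambda k]\e{tK}\\
&+\tfrac12g^2\bigl(\caD K+\lambda\caD k-t[K,\caD K]\bigr)-\tfrac16g^3[T,\caD K]+O(s^4).
\end{split}
\]
By \eqref{chi}, the term linear in $g$ has integral $O(s^5)$. The operators $[K,k]$, $[K,\caD K]$ and $[T,\caD K]$ are anti-Hermitian. So $\int B=O(s^{5/2})$, and $\int(B+B^*)$ equals the right side of the claimed formula.

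For the second term of the Dyson series we use $B(t)=\lambda k-g(t)[T,K]+O(s^2)$. The remainder contributes $O(s^5)$, and so does the term with $\lambda^2$. The other terms vanish because $\int g=\int tg=0$. The higher terms of the series are $O(s^6)$. Thus $V=1+\int B+O(s^5)$, and the lemma follows.
\end{proof}

Call a local Hermitian operator $A$ \emph{realisable} if the following holds. For every $\eps>0$ there are finitely many pulses, with durations $s_r$ and operators $b_r=V_r^*V_r-1$, and weights $\nu_r\geq0$, such that
\begin{equation}\label{realisable}
\sup_{\omega\in\caG}\Bigl|\omega\Bigl(\sum_r\nu_rb_r-A\Bigr)\Bigr|+\sum_r\nu_r\|b_r\|^2+\sum_rs_r\leq\eps.
\end{equation}
The realisable operators form a convex cone.

\begin{lemma}\label{lem negative}
The operator $-k_{il}^\kappa$ is realisable for all pseudo-sites $i\neq l$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem pulse}, each elementary $k$ is realisable: use one pulse of weight $\frac12s^{-5/2}$ and let $s\downarrow0$. This settles the case where $\{i,l\}$ is an edge. It also shows that $-\caD K=2(TKT-K)$ is realisable, since this is a finite positive combination of elementary operators.

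We proceed by induction on the graph distance from $i$ to $l$. Let $\{i,j\}$ be an edge with $j\neq l$ closer to $l$. Put $k=k_{jl}^\kappa$, so that $-k$ is realisable. The pulse with these data and with weight $\nu=1/(c_\chi s^{9/2})$ satisfies $\nu\|b\|^2=O(s^{1/2})$. Since $\omega([K,[K,k]])=0$, it also satisfies
\[
\omega(\nu b)=\omega\bigl(\caD k+2c_\chi^{-1}s^{-2}k+s^{-3/2}\caD K\bigr)+O(s^{1/2}),
\]
uniformly on $\caG$. For fixed $s$, the operator $-2c_\chi^{-1}s^{-2}k-s^{-3/2}\caD K$ is realisable. We first take $s$ small, and then add pulses that realise this operator with a small error. This shows that $\caD k=2(k_{jl}^\kappa-k_{il}^\kappa)$ is realisable. Hence so is $-k_{il}^\kappa=\frac12\caD k-k$.
\end{proof}

\subsection{Analyticity in the field}

Let $\caN$ be the set of analytic functions $\phi$ on $\{\Re z>0\}$ such that $\Re\phi(z)\leq S\Re z$, and $\phi(z)\in[-Sz,Sz]$ for real $z$. This set is convex. It is compact for locally uniform convergence, because the functions $Sz-\phi$ have nonnegative real part and are bounded at $z=1$.

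\begin{proposition}\label{prop analytic}
Let $A$ be realisable, and put $f(z)=\max_{\omega\in\caG}\omega(zS_0^{(1)}+A)$. Then $f(z)-f(0)$ agrees on $(0,\infty)$ with a function in $\caN$.
\end{proposition}

\begin{proof}
Fix a small $\eps>0$ and pulses satisfying \eqref{realisable}. Translate each pulse so that its edge has an endpoint at the origin. Choose a local Hermitian $A'$ with $\|A'-\sum_r\nu_rb_r\|\leq\eps$. We interpolate between a perturbation by $A'$ and a dilute random family of pulses.

A configuration $\xi$ assigns to each $x\in\Lambda_N$ either $0$ or the index $r$ of a pulse. Let $U_\xi$ be the time-ordered exponential over $[-s_0,0]$ of the generator obtained by adding to $K$, for every $x$ with $\xi_x\neq0$, the pulse $\xi_x$ translated by $x$.

This generator is admissible if $\eps$ is small. Indeed, each edge is modulated by at most two transposition terms, which leaves a coefficient at least $\frac{1+\Delta}4$ for $k^1$. The negative elementary terms on an edge have total weight at most $\sum_rs_r^{3/2}\leq\eps$. They involve $k^{-1}$ only if $\Delta<1$, and in that case its coefficient $\frac{1-\Delta}2$ is positive.

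Fix $z\geq0$. For small $\eta>0$ and $t\in[0,1]$, let the $\xi_x$ be independent, with $\xi_x=r$ with probability $t\eta\nu_r$. Put
\begin{gather*}
G_\xi=U_\xi P\e{(\beta-2s_0)K}U_\xi^*,\qquad W=\exp\Bigl\{\frac\eta2\sum_x\bigl(zS_x^{(1)}+(1-t)\tau_xA'\bigr)\Bigr\},\\
\Xi(t,z)=\frac1{\eta N^d}\,\bbE\log\frac{\Tr(WG_\xi W)}{\Tr(P\e{\beta K})}.
\end{gather*}
Below, $o(1)$ refers to the limit $N\to\infty$ followed by $\eta\downarrow0$.

At $t=1$, the trace $\Tr(WG_\xi W)$ has the form $\sum_{|m|\leq SN^d}c_m\e{\eta zm}$ with $c_m\geq0$. By Lemma \ref{lem LY} it has no zeros in $\Re z>0$. Therefore $\Xi(1,z)-\Xi(1,0)$ extends to a function in $\caN$. At $t=0$ there are no pulses, and Lemma \ref{lem tilt}(b) gives
\begin{equation}\label{t=0}
|\Xi(0,z)-f(z)|\leq2\eps+o(1).
\end{equation}

Let $\rho_\xi$ be the state with density matrix proportional to $WG_\xi W$, and let $\xi^r$ be $\xi$ with its value at the origin set to $r$. By translation invariance and Duhamel's formula,
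\begin{equation}\label{derivative}
\partial_t\Xi=\bbE\Bigl[\sum_r\nu_r\log\rho_{\xi^0}(\widetilde V_r^*\widetilde V_r)-\rho_\xi(\widetilde A)\Bigr],
\end{equation}
where
\[
\widetilde V_r=WU_{\xi^r}U_{\xi^0}^{-1}W^{-1},\qquad\widetilde A=\tfrac12\int_{-1}^1W^yA'W^{-y}\,\dd y.
\]
The operator $U_{\xi^r}U_{\xi^0}^{-1}$ is the time-ordered exponential of the terms of pulse $r$, each conjugated by the evolution of $\xi^0$ up to time $0$. We expand this conjugation, and the one by $W$, in commutators. For small $\eta$ the series converge uniformly in $N$, $t$ and $\xi$, so the operators $\widetilde V_r^{\pm1}$ are uniformly bounded.

A term of fixed order in these series depends only on $\xi$ in a bounded neighbourhood of the origin, where $\xi$ vanishes with probability $1-O(\eta)$. Terms involving a commutator with $\log W$ carry a factor $\eta$. It follows that $\bbE\|\widetilde V_r^*\widetilde V_r-1-b_r\|=o(1)$ and $\|\widetilde A-A'\|=o(1)$. Also $\xi=\xi^0$ with probability $1-O(\eta)$. Since $|\log(1+y)-y|\leq y^2$ for $|y|\leq\frac12$, we get from \eqref{realisable} and \eqref{derivative} that $|\partial_t\Xi|\leq2\eps+o(1)$, uniformly in $t$.

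Together with \eqref{t=0} and the compactness of $\caN$, this gives $\phi_\eps\in\caN$ with $|f(z)-f(0)-\phi_\eps(z)|\leq8\eps$ for all $z>0$. Let $\eps\downarrow0$ and use compactness again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm length}]
Up to a constant, $-|\vec\Sigma_L|^2$ is a positive combination of the operators $-k_{il}^\kappa$. Put
\[
f_L(z)=\max_{\omega\in\caG}\omega\bigl(zS_0^{(1)}-|\vec\Sigma_L|^2\bigr).
\]
By Lemma \ref{lem negative} and Proposition \ref{prop analytic}, $f_L-f_L(0)$ extends to a function in $\caN$. Along a subsequence, these functions converge to some $\phi\in\caN$, and $-f_L(0)$ converges to a number $r$.

Let $z\geq2m^\star$. Since $\omega(|\vec\Sigma_L|^2)\geq\omega(S_0^{(1)})^2$, we have $f_L(z)\leq zm^\star-(m^\star)^2$. In an ergodic state, $\omega(|\vec\Sigma_L|^2)\to|\omega(\vec S_0)|^2$. An ergodic state with $\omega(S_0^{(1)})=m^\star$ therefore shows that $f_L(z)\to zm^\star-(m^\star)^2$. Hence
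\[
\phi(z)=zm^\star-(m^\star)^2+r
\]
for large $z$, and by analyticity for all $z>0$. As $\phi(z)\to0$ when $z\downarrow0$, we get $r=(m^\star)^2$. But $-f_L(0)=\min_{\omega\in\caG}\omega(|\vec\Sigma_L|^2)$, so every ergodic $\omega\in\caG$ has $|\omega(\vec S_0)|\geq m^\star$. This proves the first claim.

For the second claim, decompose $\omega$ into ergodic states $\omega'$. The limit equals the average of $\exp(h\,\omega'(S_0^{(1)}))$. By the first claim and the uniqueness of the decomposition, this is the uniform average of $\exp(hm^\star n^{(1)})$ over $\vec n\in\bbS$.
\end{proof}

We will need the following uniform version.

\begin{lemma}\label{lem uniform}
As $L\to\infty$, $\sup_{\omega\in\caG}\omega\bigl((|\vec\Sigma_L|^2-(m^\star)^2)^2\bigr)\to0$.
\end{lemma}

\begin{proof}
Theorem \ref{thm length} gives $\omega(|\vec\Sigma_L|^2)\geq(m^\star)^2$ for all $\omega\in\caG$. By compactness, it suffices to show that $\limsup\omega_L(|\vec\Sigma_L|^4)\leq(m^\star)^4$ whenever $\omega_L\to\omega$ in $\caG$ along a sequence $L\to\infty$.

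Up to commutators of norm $O(L^{-d})$, the operator $|\vec\Sigma_L|^4$ is a fixed positive multiple of $\int_\bbS(\vec n\cdot\vec\Sigma_L)^4\,\dd\vec n$. For fixed $\vec n$ the operators $\vec n\cdot\vec S_x$ commute. By convexity and translation invariance,
\[
\omega_L\bigl((\vec n\cdot\vec\Sigma_L)^4\bigr)\leq\omega_L\bigl((\vec n\cdot\vec\Sigma_{L'})^4\bigr)+CL'/L\qquad(L'\leq L).
\]
So the upper limit is at most $\lim_{L'\to\infty}\omega(|\vec\Sigma_{L'}|^4)=(m^\star)^4$.
\end{proof}

\section{Spin stiffness}
\label{sec stiff}

Fix $(\beta_0,\Delta_0)$ with $\mu=m^\star(\beta_0,\Delta_0)>0$. From now on $\kappa$, $\bbS$ and $\caG$ refer to this point. Unless stated otherwise, constants depend only on $d$, $S$ and $\mu$.

We consider the model on $\Lambda_N$ with parameters $(\beta,\Delta)$, where $\Delta\in(-1,1]$, in a field $h>0$. Define normalised block spins $\vec M_x=\mu^{-1}\tau_x\vec\Sigma_L$, and put $M_x^\pm=M_x^{(1)}\pm\ii M_x^{(2)}$. For $v:\Lambda_N\to\bbC$, let $\langle\cdot\rangle_v$ be the state with density matrix
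\begin{equation}\label{state v}
\frac1{Z(v)}\exp\Bigl\{-\beta H+h\sum_xS_x^{(1)}+\frac12\sum_x\bigl(\bar v_xM_x^++v_xM_x^-\bigr)\Bigr\}.
\end{equation}
Put $F(v)=\log(Z(v)/Z(0))$ and $u_x(v)=\langle M_x^+\rangle_v$. Then $|u_x|\leq S/\mu$, and $F$ is convex with gradient $u$:
\begin{equation}\label{convex}
F(v')\geq F(v)+\sum_x\Re\bigl(\overline{u_x(v)}\,(v'_x-v_x)\bigr).
\end{equation}

\begin{lemma}\label{lem local}
For every $\eps>0$ there are $L\geq1/\eps$ and $\delta\in(0,1)$ with the following property. If $|\beta-\beta_0|+|\Delta-\Delta_0|\leq\delta$, $0<h\leq\delta$ and $\|v\|_\infty\leq2\delta$, then every cube $B\subset\Lambda_N$ of side at least $1/\delta$ satisfies
\[
\sum_{x\in B}\bigl|\langle|\vec M_x|^2\rangle_v-1\bigr|\leq\eps|B|.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem uniform}, choose $L$ so that $\omega((|\vec M_0|^2-1)^2)\leq\eps^2/2$ on $\caG$. Suppose that no $\delta$ works. Take counterexamples with $\delta\to0$ and average their translates over $B$. By the Cauchy--Schwarz inequality, any limit point has $\omega((|\vec M_0|^2-1)^2)\geq\eps^2$. This contradicts (G4).
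\end{proof}

Let $\eps\leq2^{-8}$, and take $L$ and $\delta$ from the lemma. For the rest of this section we assume that
\begin{equation}\label{standing}
|\beta-\beta_0|+|\Delta-\Delta_0|\leq\delta,\qquad0<h\leq\delta,\qquad u_x(0)\geq1-\eps.
\end{equation}
The last condition says that the magnetisation in the field $h$ is at least $(1-\eps)\mu$. All estimates will be uniform in $h$ and $N$.

\subsection{The stiffness as a Dirichlet form}

For $f:\Lambda_N\to[0,\infty)$ and real $\varphi$, define the stiffness
\begin{equation}\label{def E}
\caE_f(\varphi)=-\frac{\dd^2}{\dd s^2}F(f\e{\ii s\varphi})\Big|_{s=0}=\sum_xf_xu_x(f)\varphi_x^2-\sum_{x,y}f_xf_yG_{xy}\varphi_x\varphi_y.
\end{equation}
Here $G_{xy}$ is the Duhamel correlation of $M_x^{(2)}$ and $M_y^{(2)}$ in the state $\langle\cdot\rangle_f$. We have used the rotation by $\pi$ about the 1-axis, which shows that $F(\bar v)=F(v)$ and that $u_x(f)$ is real.

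Take the usual spin basis with the axes permuted cyclically, so that $S^{(1)}$ is diagonal and $S^{(2)}$ has nonnegative entries. Since $|\Delta|\leq1$, the off-diagonal entries of $-H$ are nonnegative in this basis. Hence $0\leq G_{xy}\leq(S/\mu)^2$. Rotating all fields about the 3-axis gives the Ward identity
\[
u_x(f)=\sum_yG_{xy}(f_y+\mu h).
\]
Therefore
\begin{equation}\label{Dirichlet}
\caE_f(\varphi)=\frac12\sum_{x,y}w_{xy}(\varphi_x-\varphi_y)^2+\sum_xw_x\varphi_x^2,
\end{equation}
with nonnegative conductances $w_{xy}=f_xf_yG_{xy}$ and $w_x=\mu hf_x\sum_yG_{xy}$. We think of $w_x$ as a conductance from $x$ to the ground. The Ward identity also gives
\begin{equation}\label{w bounds}
w_x+\sum_yw_{xy}\leq\frac S\mu f_x,\qquad w_x\geq\frac{\mu h}{\mu h+\|f\|_\infty}\,f_xu_x(f).
\end{equation}

We record two consequences of Lemma \ref{lem cons}. Let $|\varphi|\leq1$, and replace $(\bar v,v)$ in \eqref{state v} by $(f\e{-\ii s\varphi},f\e{\ii s\varphi})$ with $s$ complex. For $|s|<\frac32$ the total fields lie in $\Omega$. By part (c), the expectations of $M_x^\pm$ and $|\vec M_x|^2$ are bounded by $C$ for $|s|\leq1$. The continuation of $F$ is even in $s$, so Cauchy's estimates give
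\begin{equation}\label{Taylor}
\bigl|F(f\e{\ii s\varphi})-F(f)+\tfrac12s^2\caE_f(\varphi)\bigr|\leq Cs^4\sum_xf_x\qquad(0\leq s\leq\tfrac12).
\end{equation}
Next, let $\mathcal C\subset\bbC$ be a closed sector with vertex $0$ and opening less than $\pi$, which contains the positive real axis. Apply part (a), after a rotation, to each open half-plane through the origin containing $\mathcal C\setminus\{0\}$. This gives
\begin{equation}\label{sector}
v_x\in\mathcal C\text{ for all }x\quad\Longrightarrow\quad u_x(v)\in\mathcal C\text{ for all }x.
\end{equation}

\subsection{Comparison of different fields}

The next inequality is the key to the proof. In a Gaussian spin-wave model, $\caE_{f'}(\varphi)$ would be the minimum over spin angles $\theta$ of an elastic energy plus $\sum_xf'_x(\theta_x-\varphi_x)^2$, and this elastic energy would dominate $\caE_f(\theta)$ for every $f$. The quantum model satisfies the resulting inequality up to a small error.

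\begin{proposition}\label{prop compare}
Let $B$ be a cube of side at least $1/\delta$, and let $0<q\leq\delta$. Given $f':B\to[0,q]$ and $\varphi:B\to[-1,1]$, there exists $\theta:B\to[-1,1]$ such that, for every $f:B\to[0,q]$,
\[
\caE_{f'}(\varphi)\geq\caE_f(\theta)+\sum_{x\in B}f'_x(\theta_x-\varphi_x)^2-C\eps^{1/4}q|B|.
\]
Here the fields are extended by zero outside $B$.
\end{proposition}

\begin{proof}
Write $t=q|B|$. All sums are over $B$.

\emph{Step 1: aligned fields.} Let $g:B\to[0,2q]$. By \eqref{convex} and \eqref{standing},
\begin{equation}\label{aligned}
(1-\eps)\sum g_x\leq F(g)\leq\sum g_xu_x(g).
\end{equation}
Since $u_x(g)^2\leq\langle|\vec M_x|^2\rangle_g$, Lemma \ref{lem local} gives $\sum g_x(u_x(g)-1)_+\leq\eps t$. Hence
\begin{equation}\label{aligned 2}
\Bigl|F(g)-\sum g_x\Bigr|\leq2\eps t,\qquad\sum g_x|u_x(g)-1|\leq4\eps t.
\end{equation}

\emph{Step 2: a small twist hardly shortens the magnetisation.} Take $g=f'+\eps^{1/2}q$ on $B$. Let $\langle\cdot\rangle_s$ be the analytic continuation in $s$ of $\langle\cdot\rangle_{g\e{\ii s\varphi}}$, and put
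\[
\Gamma_x(s)=\langle|\vec M_x|^2\rangle_s-\langle M_x^+\rangle_s\langle M_x^-\rangle_s.
\]
By \eqref{aligned 2}, $\sum|u_x(g)-1|\leq4\eps^{1/2}|B|$. With Lemma \ref{lem local}, this gives $\sum\Gamma_x(0)\leq C\eps^{1/2}|B|$.

Let $s\in[0,\frac12]$. Then $\Gamma_x(s)\geq0$, because $\langle\cdot\rangle_s$ is a state. We claim that also $\Gamma_x(\ii s)\geq-C\eps$. At $\ii s$ the fields $a,b$ are real and positive, so Lemma \ref{lem cons}(b) gives
\[
\tfrac12\langle M_x^+M_x^-+M_x^-M_x^+\rangle_{\ii s}\geq\langle M_x^+\rangle_{\ii s}\langle M_x^-\rangle_{\ii s}-CL^{-d}.
\]
The error comes from coinciding pseudo-sites and is bounded using part (c). Moreover $\langle(M_x^{(3)})^2\rangle_{\ii s}\geq0$, since the exponential in \eqref{state v} now has nonnegative entries in the $S^{(3)}$ basis. As $L\geq1/\eps$, the claim follows.

The function $\Gamma_x$ is even, analytic and bounded by $C$ on the unit disc. The quadratic terms therefore cancel in
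\[
\Gamma_x(s)+\Gamma_x(\ii s)=2\Gamma_x(0)+O(s^4).
\]
Thus $0\leq\Gamma_x(s)\leq2\Gamma_x(0)+C(\eps+s^4)$. Choose $s=\eps^{1/8}$ and $v=g\e{\ii s\varphi}$. Applying Lemma \ref{lem local} to $v$, we obtain
\begin{equation}\label{pure}
\sum\bigl||u_x(v)|-1\bigr|\leq\sum\bigl||u_x(v)|^2-1\bigr|\leq C\eps^{1/2}|B|.
\end{equation}

\emph{Step 3: convexity.} By \eqref{sector}, we can write $u_x(v)=|u_x(v)|\e{\ii s\theta_x}$ with $|\theta_x|\leq1$. Take $v'=f\e{\ii s\theta}$ in \eqref{convex}. Using \eqref{pure} and $s^4=\eps^{1/2}$,
\[
\begin{split}
F(v')-F(v)&\geq\sum f_x|u_x(v)|-\sum g_x|u_x(v)|\cos\bigl(s(\theta_x-\varphi_x)\bigr)\\
&\geq\sum f_x-\sum f'_x+\tfrac12s^2\sum f'_x(\theta_x-\varphi_x)^2-C\eps^{1/2}t.
\end{split}
\]
On the other hand, $|F(v)-F(f'\e{\ii s\varphi})|\leq C\eps^{1/2}t$, because the gradient of $F$ is bounded. So \eqref{Taylor} and \eqref{aligned 2}, applied to $f$ and to $f'$, give
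\[
F(v')-F(v)\leq\sum f_x-\sum f'_x+\tfrac12s^2\bigl(\caE_{f'}(\varphi)-\caE_f(\theta)\bigr)+C\eps^{1/2}t.
\]
Compare the two bounds and divide by $\frac12s^2=\frac12\eps^{1/4}$.
\end{proof}

\section{Continuity -- Proof of Theorem \ref{thm cont}}
\label{sec cont}

\subsection{Growth of the stiffness}

We keep the notation of Section \ref{sec stiff}. Put
\[
c_*=\frac\mu{80dS},\qquad c_0=\frac1{80},\qquad c_1=\tfrac12\,6^{-d}c_0c_*^2.
\]
Fix a multiple $\ell\geq6$ of $3$ such that
\begin{equation}\label{ell}
(\ell-4)^d\geq\tfrac12\ell^d,\qquad c_1\ell^{d-2}\geq16\cdot6^d.
\end{equation}
This is the only place where $d\geq3$ is used. For an integer $R_0\geq1/\delta$, define
\begin{gather*}
R_j=\ell^jR_0,\qquad B_j=\{0,\dots,R_j-1\}^d,\\
t_j=\frac{\mu^2}{2S^2}\bigl(c_1\ell^{d-2}\bigr)^j,\qquad q_j=\frac{t_j}{|B_j|},\qquad f_j=q_j\mathbf 1_{B_j}.
\end{gather*}
The total strengths $t_j$ do not depend on $R_0$ and tend to infinity. The fields themselves decrease: $q_0\leq\delta$ and $q_{j+1}=c_1\ell^{-2}q_j$. Let
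\[
\gamma_j=t_j^{-1}\caE_{f_j}(1)
\]
be the normalised conductance to the ground at scale $j$.

\begin{proposition}\label{prop growth}
There are $\eps_0,c_2>0$, depending only on $d$, $S$ and $\mu$, with the following property. Assume \eqref{standing} with $\eps\leq\eps_0$. If $q_J\leq\mu h$ and $N\geq5R_J$, then $\gamma_j\geq c_2$ for all $j\leq J$.
\end{proposition}

\begin{proof}
Let $|z|$ denote the maximum norm on $\bbZ^d$. With the conductances of $\caE_{f_j}$, put
\[
\pi_j(z)=t_j^{-1}\sum_xw_{x,x+z}\qquad(|z|<R_j).
\]
This function is invariant under permutations and sign changes of the coordinates. Call $z$ \emph{long} at scale $j$ if $c_*R_j/\ell\leq|z|<R_j$, and let
\[
\alpha_j=\gamma_j+\sum_{z\text{ long}}\pi_j(z).
\]
We first show that $\alpha_j\geq c_0$, going up in scale. We then bound $\gamma_j$, going down.

Write $\nabla_z\theta(x)=\theta_{x+z}-\theta_x$, and let $\|\cdot\|_D$ be the $\ell^2$ norm on $D$. Let $D$ be a cube of side $rR_j$. We average \eqref{Dirichlet} over the fields $f=q_j\mathbf 1_{B_j+y}$ with $y\in D-B_j$. There are at most $(r+1)^d|B_j|$ of these fields, and their conductances are translates of those of $\caE_{f_j}$. So at least one of them satisfies
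\begin{equation}\label{average}
\caE_f(\theta)\geq\frac{q_j}{(r+1)^d}\Bigl(\frac12\sum_z\pi_j(z)\|\nabla_z\theta\|_D^2+\gamma_j\|\theta\|_D^2\Bigr).
\end{equation}
Its support lies within distance $R_j$ of $D$.

When comparing scales $j$ and $j+1\leq J$, we apply Proposition \ref{prop compare} with $q=q_j$, in the cube of side $5R_{j+1}$ concentric with $B_{j+1}$. This cube contains the supports of all fields used below. The error term is at most $C\eps^{1/4}t_j$.

\smallskip
\emph{Step 1: $\alpha_j\geq c_0$ for all $j\leq J$.} By \eqref{def E} and \eqref{aligned},
\[
\alpha_0\geq\gamma_0\geq1-\eps-t_0(S/\mu)^2\geq\tfrac14.
\]
Suppose that $\alpha_j\geq c_0$ with $j<J$. Tile $B_{j+1}$ by translates of $B_j$. Let $Q$ be a tile outside the two outermost layers, so that the concentric cube $D$ of side $5R_j$ lies in $B_{j+1}$. We claim that
\begin{equation}\label{cut}
\caE_{f_{j+1}}(\mathbf 1_Q)\geq\tfrac1{20}q_{j+1}|Q|.
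\end{equation}
Take $\theta$ from Proposition \ref{prop compare} with $f'=f_{j+1}$ and $\varphi=\mathbf 1_Q$. If $\eps_0$ is small, the error term is at most $\frac1{80}q_{j+1}|Q|$. So \eqref{cut} holds if $\|\theta-\mathbf 1_Q\|_{B_{j+1}}^2\geq\frac1{16}|Q|$.

Otherwise,
\[
\|\theta\|_Q\geq\tfrac34|Q|^{1/2},\qquad\|\theta\|_{D\setminus Q}\leq\tfrac14|Q|^{1/2}.
\]
Let $z$ be long at scale $j$, and put $n=\lceil R_j/|z|\rceil\leq2\ell/c_*$. Then $Q+nz\subset D\setminus Q$, and the triangle inequality gives $n\|\nabla_z\theta\|_D\geq\frac12|Q|^{1/2}$. By \eqref{average} with $r=5$, there is a field $f$ with
\[
\caE_f(\theta)\geq6^{-d}q_j\,\alpha_j\,\frac{c_*^2}{32\ell^2}|Q|\geq\tfrac1{16}q_{j+1}|Q|.
\]
So \eqref{cut} holds in this case too.

With the conductances at scale $j+1$, the left side of \eqref{cut} equals $\sum_{x\in Q}\bigl(w_x+\sum_{y\notin Q}w_{xy}\bigr)$. Pairs with $|x-y|<c_*R_j$ involve at most $2dc_*|Q|$ sites $x$. By \eqref{w bounds}, they contribute at most $\frac1{40}q_{j+1}|Q|$. The ground and the long pairs therefore contribute at least $\frac1{40}q_{j+1}|Q|$. Summing over the $(\ell-4)^d$ choices of $Q$ and using \eqref{ell}, we get $\alpha_{j+1}\geq\frac1{80}=c_0$.

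\smallskip
\emph{Step 2: if $j<J$ and $\gamma_j<c_2$, then $\gamma_{j+1}<c_2$.} Here $c_2\leq c_0/2$ is a small constant chosen below, and $\eps_0$ is then taken so small that the error term is at most $c_2t_j$. Apply Proposition \ref{prop compare} with $f'=f_j$ and $\varphi=1$. We obtain $\theta$ such that
\begin{equation}\label{cheap}
\|\theta-1\|_{B_j}^2\leq2c_2|B_j|,\qquad\caE_f(\theta)\leq2c_2t_j
\end{equation}
for all fields $f$ allowed in that proposition.

Let $D$ be the cube of side $3R_{j+1}$ concentric with $B_{j+1}$. By Step 1, the long vectors have $\pi_j$-mass at least $c_0/2$. By \eqref{average}, \eqref{cheap} and the symmetry of $\pi_j$, there is a long vector $z$ such that
\begin{equation}\label{flat}
\|\nabla_{z'}\theta\|_D^2\leq Cc_2|B_j|
\end{equation}
for every image $z'$ of $z$ under permutations and sign changes of the coordinates. For each coordinate vector $e_i$, the vector $2|z|e_i$ is a sum of two such images.

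Let $\varrho$ be the least multiple of $2|z|$ that is at least $R_j$; then $R_j\leq\varrho<3R_j$. The cubes
\[
B_j+\varrho k,\qquad k\in\{0,\dots,\ell/3-1\}^d,
\]
are disjoint and lie in $B_{j+1}$. Each can be reached from $B_j$ by at most $C$ translations by images of $z$, without leaving $D$. By \eqref{cheap} and \eqref{flat}, and for $c_2$ small enough,
\[
\|\theta\|_{B_j+\varrho k}\geq(1-C\sqrt{c_2})\,|B_j|^{1/2}\geq\tfrac12|B_j|^{1/2}.
\]
Hence $\|\theta\|_{B_{j+1}}^2\geq\frac143^{-d}|B_{j+1}|$. Now use \eqref{average} at scale $j+1$, with the cube $B_{j+1}$ and $r=1$. Together with \eqref{cheap}, it gives
\[
\tfrac146^{-d}\,t_{j+1}\gamma_{j+1}\leq2c_2t_j.
\]
By \eqref{ell}, $\gamma_{j+1}\leq c_2/2$.

\smallskip
Finally, since $q_J\leq\mu h$, the bounds \eqref{w bounds} and \eqref{aligned} give $\gamma_J\geq\frac12(1-\eps)>c_2$. Step 2 then implies that $\gamma_j\geq c_2$ for all $j\leq J$.
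\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm cont}]
By convexity, $m^\star$ is the infimum over $h>0$ of the difference quotients in \eqref{def m}, which are continuous in $(\beta,\Delta)$. So $m^\star$ is upper semicontinuous. Suppose that it is discontinuous at $(\beta_0,\Delta_0)$. Then $\mu=m^\star(\beta_0,\Delta_0)>0$, and there are $0<\eps\leq\min(\eps_0,2^{-8})$ and $(\beta_n,\Delta_n)\to(\beta_0,\Delta_0)$ with
\[
m^\star(\beta_n,\Delta_n)\leq(1-2\eps)\mu.
\]
Take $L$ and $\delta$ from Lemma \ref{lem local}.

\emph{Step 1: a state with reduced magnetisation.} Let $m_{n,N}(h)$ be the magnetisation per site on $\Lambda_N$ with parameters $(\beta_n,\Delta_n,h)$. For fixed $h>0$, convexity gives
\[
\liminf_{n\to\infty}\liminf_{N\to\infty}m_{n,N}(h)\geq\frac{p(\beta_0,\Delta_0,h)-p(\beta_0,\Delta_0,0)}h\geq\mu.
\]
For fixed $n$, it gives $\lim_{h\downarrow0}\limsup_Nm_{n,N}(h)=m^\star(\beta_n,\Delta_n)$. So for large $n$ there are $0<h_n'<h_n''$, with $h_n''\to0$, such that
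\[
m_{n,N}(h_n')<(1-\eps)\mu<m_{n,N}(h_n'')
\]
for all large $N$. Choose $J_n\geq n$ with $t_{J_n}\ell^{-dJ_n}\leq\mu h_n'$. Then choose a large $N_n\geq5n\ell^{J_n}$, and $h_n\in[h_n',h_n'']$ with $m_{n,N_n}(h_n)=(1-\eps)\mu$.

For fixed $j$ and $R_0\geq1/\delta$, these systems satisfy the assumptions of Proposition \ref{prop growth} once $n$ is large. By (G4), their Gibbs states converge along a subsequence to some $\omega\in\caG$. Let $\vec{\mathfrak m}$ be the random vector $\mu^{-1}\omega'(\vec S_0)$, where $\omega'$ is drawn from the ergodic decomposition of $\omega$; if $\kappa=0$ we project it onto the 1--2 plane. By Theorem \ref{thm length},
\begin{equation}\label{contra}
\vec{\mathfrak m}\in\bbS\quad\text{almost surely},\qquad\bbE\,\mathfrak m^{(1)}=1-\eps.
\end{equation}
We will show that $\vec{\mathfrak m}=(1,0,0)$ almost surely, which is a contradiction.

\emph{Step 2: rotating the field is costly.} For $\alpha\in[0,\pi)$, \eqref{sector} shows that $u_x(f_j\e{\ii\alpha})$ lies in the sector of arguments $[0,\alpha]$. Hence $F(f_j\e{\ii\alpha})$ is nonincreasing on $[0,\pi]$. For $\alpha$ below a small constant, \eqref{Taylor} and Proposition \ref{prop growth} bound it by $F(f_j)-\frac14c_2\alpha^2t_j$. So for every $\alpha\in(0,\pi]$ there is $c(\alpha)>0$, independent of $j$, $R_0$ and $n$, such that for large $n$
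\begin{equation}\label{cost}
F(f_j\e{\ii\alpha})\leq F(f_j)-c(\alpha)t_j.
\end{equation}

Let $\vec Y=|B_j|^{-1}\sum_{x\in B_j}\vec M_x$. By \eqref{aligned}, $F(f_j)\leq t_j\langle Y^{(1)}\rangle_{f_j}$. For fixed $j$, the field $q_j$ tends to zero as $R_0\to\infty$. So (G2) and (G4) give
\begin{equation}\label{top}
\limsup_{R_0\to\infty}\limsup_{n\to\infty}F(f_j)\leq t_j.
\end{equation}

Let $\vec n\in\bbS$ make an angle $\alpha\in(0,\pi]$ with $(1,0,0)$. Let $F_{\vec n}$ be the change in $\log Z(0)$ when $t_j\,\vec n\cdot\vec Y$ is added to the exponent. Use the basis with $S^{(1)}$ diagonal, as in Section \ref{sec stiff}. The resulting exponent has the same diagonal as the one for $v=f_j\e{\ii\alpha}$, and the latter's off-diagonal entries are the absolute values of the former's. Therefore
\begin{equation}\label{PF}
F_{\vec n}\leq F(f_j\e{\ii\alpha}).
\end{equation}

\emph{Step 3: the support of $\vec{\mathfrak m}$.} Fix $\lambda>0$ and let $A=\lambda\,\vec n\cdot\vec Y$. This is a sum of single-site operators. Their norms add up to at most $C\lambda$, and each is at most $C\lambda/|B_j|$. Let $X$ be the exponent in \eqref{state v} at $v=0$. If $|B_j|\geq\lambda$, then
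\[
2\|A\|+\|\e{-A/2}X\e{A/2}-X\|\leq C\lambda,
\]
where $C$ may now also depend on $\beta_0$. Use the state of Lemma \ref{lem tilt}(a) as a trial state in the finite-volume variational principle. This gives
\[
F_{\vec n}\geq\frac{t_j}\lambda\log\bigl\langle\e{\lambda\vec n\cdot\vec Y}\bigr\rangle_0-C\lambda.
\]
Let $n\to\infty$ along the subsequence, and then $R_0\to\infty$. By the mean ergodic theorem, the expectation converges to $\bbE\,\e{\lambda\vec n\cdot\vec{\mathfrak m}}$. Combining this with \eqref{cost}, \eqref{top} and \eqref{PF}, we get
\[
\frac1\lambda\log\bbE\,\e{\lambda\vec n\cdot\vec{\mathfrak m}}\leq1-c(\alpha)+\frac{C\lambda}{t_j}.
\]
Let $j\to\infty$ and then $\lambda\to\infty$. It follows that $\vec n\cdot\vec{\mathfrak m}\leq1-c(\alpha)$ almost surely, so $\vec n$ is not in the support of $\vec{\mathfrak m}$. This holds for every $\vec n\in\bbS$ other than $(1,0,0)$, contradicting \eqref{contra}.
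\end{proof}

\begin{proof}[Proof of Corollary \ref{cor crit}]
The first claim follows from Theorem \ref{thm cont}, since $m^\star=0$ for $\beta<\beta_{\rm c}$. By convexity and translation invariance, $N^{-2d}\sum_{x,y}\langle S_x^{(1)}S_y^{(1)}\rangle\leq\langle(\Sigma_L^{(1)})^2\rangle$ for every fixed $L$ and large $N$. Let $N\to\infty$ using (G4), and then $L\to\infty$ using Lemma \ref{lem uniform} with $m^\star=0$.
\end{proof}

\appendix

\section{Proof of the Lee--Yang lemma}
\label{app LY}

\begin{proof}[Proof of Lemma \ref{lem LY}]
Say that an operator $A$ is \emph{Lee--Yang} if $A=0$, or if $\langle\otimes_iv_i,A\otimes_iv'_i\rangle\neq0$ for all $v_i,v'_i\in\caK$. In the eigenbasis of $\sigma^{(1)}$, the vectors of $\caK$ are the nonzero multiples of $(1,z)$ with $|z|<1$. The condition therefore says that a multi-affine polynomial, whose coefficients are the entries of $A$, has no zero in the open polydisc. The class is closed under tensor products and, by Hurwitz's theorem, under limits. It contains every one-body matrix that maps $\caK$ into itself.

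If $a+bz+cz'+dzz'$ has no zero for $|z|,|z'|<1$, then setting $z=z'$ shows that $a\neq0$ and $|d|\leq|a|$. So $a+dy\neq0$ for $|y|<1$; this is the Asano contraction. Let $D_y=\otimes_i\operatorname{diag}(1,y)$, and contract one pair of variables at each pseudo-site. If $A$ and $B$ are nonzero Lee--Yang operators and $|y|<1$, we find that $AD_yB$ is Lee--Yang and that $\Tr(AD_y)\neq0$. Letting $y\to1$ shows that the class is closed under products. Since $\e{\zeta\sum_xS_x^{(1)}}$ is a nonzero multiple of $D_{\exp(-\zeta)}$, it remains to show that the factors in the lemma are Lee--Yang.

By the product formula, we may treat each term of an admissible operator separately. For $B=a\sigma^++b\sigma^-$, we have $B^*\sigma^{(1)}+\sigma^{(1)}B=2\operatorname{diag}(\Re b,\Re a)\geq0$ in the $\sigma^{(3)}$ basis. So $\e{tB}$ maps $\caK$ into itself for $t\geq0$.

For $t\geq0$, the operator $\exp(tk_{ij}^{\pm1})$ is a positive multiple of $1+r(k_{ij}^{\pm1}+\frac12)$ with $r\geq0$. In the $\sigma^{(3)}$ basis, take row vectors $(1,z),(1,z')$ and column vectors $(y,1),(y',1)$, where all four variables have positive real part. The two matrix elements are
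\[
(z+y)(z'+y')+r(z+y')(z'+y),\qquad(z+y)(z'+y')+r(z+z')(y+y').
\]
They differ only by a relabelling of the variables. For $y\neq y'$, the map $\psi(z)=(z+y)/(z+y')$ sends the right half-plane to a disc that does not contain $0$; for $y=y'$ it equals $1$. So $\psi(z)/\psi(z')\notin(-\infty,0]$, and both matrix elements are nonzero.

Finally, $P_x$ is the limit of $\exp\bigl(t\sum(T_{ij}-1)\bigr)$ as $t\to\infty$, where the sum is over pairs of pseudo-sites of $x$. So $P$ is Lee--Yang as well.
\end{proof}

\section{Lemma on tilted states}

Write $\Ent(\rho)=-\Tr\rho\log\rho$ and $\rho(A)=\Tr\rho A$.

\begin{lemma}\label{lem tilt}
\textup{(a)} Let $X$ and $A$ be Hermitian matrices, and let $P\neq0$ be an orthogonal projection commuting with $X$. Put $Z=\Tr P\e{X}$, $\rho=P\e{X}/Z$ and $\rho^A=\e{A/2}\rho\,\e{A/2}/\rho(\e{A})$. Then $\rho^A(A)\geq\log\rho(\e{A})$, and
\[
\Ent(\rho^A)+\rho^A(X)\geq\log Z-2\|A\|-\|\e{-A/2}X\e{A/2}-X\|.
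\]
Moreover, $|\rho^A(B)|\leq\|\e{-A/2}B\e{A/2}-B\|$ whenever $PB=0$.

\textup{(b)} In the setting of Section \ref{sec LY}, let $A_0$ be local and Hermitian. As $N\to\infty$ and then $\eta\downarrow0$,
\[
\frac1{\eta N^d}\log\frac{\Tr\bigl(\e{\eta\sum_x\tau_xA_0}P\e{\beta K}\bigr)}{\Tr(P\e{\beta K})}=\max_{\omega\in\caG_{\beta,\Delta}}\omega(A_0)+o(1).
\]
\end{lemma}

\begin{proof}
(a) The first inequality is the convexity of $t\mapsto\log\rho(\e{tA})$. Put $\rho'=\rho^{1/2}\e{A}\rho^{1/2}/\rho(\e{A})$, which has the same spectrum as $\rho^A$. Since $\rho'\leq\e{2\|A\|}\rho$ and the logarithm is operator monotone,
\[
\Ent(\rho')+\rho'(X)\geq\log Z-2\|A\|.
\]
For any $B$ we have $\rho^A(\e{-A/2}B\e{A/2})=\Tr(\e{A}\rho B)/\rho(\e{A})$. This equals $\rho'(X)$ if $B=X$, and it vanishes if $PB=0$. The remaining claims follow.

(b) Put $A=\eta\sum_x\tau_xA_0$ and $B=\sum_x(1-P_x)$. The Golden--Thompson and Peierls inequalities give
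\[
\Tr\bigl(\e{A}\e{\beta K-tB}\bigr)\geq\Tr\e{\beta K+A-tB}\geq\Tr\bigl(P\e{P(\beta K+A)P}\bigr).
\]
Letting $t\to\infty$ and using (G2), we obtain the lower bound.

For the upper bound, apply (a) with $X=\beta K$. The quantity in question is at most $\rho^A(A_0)$. For small $\eta$, the commutator expansion shows that all error terms in (a) are $O(\eta N^d)$. Let $\omega$ be a limit point of $\rho^A$ as $N\to\infty$ and $\eta\downarrow0$. It is translation invariant, and $\omega(P_x)=1$. By subadditivity, its mean entropy is at least the upper limit of $N^{-d}\Ent(\rho^A)$ along the chosen sequence. Hence $\omega$ attains the maximum in (G1), and $\omega\in\caG_{\beta,\Delta}$.
\end{proof}

\renewcommand{\refname}{\small References}
\end{document}
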